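\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\uc}{\upsilon_{\mathrm c}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cov}{\mathrm{cov}}

\begin{document}
\title{The height of an interface in a weak external field,\\ up to the wetting point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a gradient interface with uniformly convex interaction in dimension $d\geq2$, lying above an attractive hard wall and pressed against it by a potential of small intensity $\lambda$. Velenik determined the order of its height below the wetting point. We find the exact asymptotics, for every such interaction. We also treat the wetting point itself, where we obtain the exact asymptotics for the Gaussian interaction and determine the height within a factor $2$ for the others.

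The analysis of that point shows that the two-dimensional wetting transition is continuous, and of infinite order in the Gaussian case.
\end{abstract}

\section{Introduction and results}
\subsection{Effective interface models}
Let $d\geq 2$ and $\Lambda_N=\{-N,\dots,N\}^d$. The energy of a configuration is $\Phi(X)=\sum_{\langle i,j\rangle}\U(X_i-X_j)$, where $\U\in C^2$ is even, $\U(0)=0$ and $0<c_-\leq\U''\leq c_+<\infty$. For $\lambda,\upsilon\geq0$ we consider the measure
$$
\mathrm{P}_{N,+,\lambda,\upsilon}(\dd X)=\frac1{Z_{N,+,\lambda,\upsilon}}\exp\Bigl\{-\Phi(X)-\lambda\sum_{i\in\Lambda_N}\V(X_i)\Bigr\}\prod_{i\in\Lambda_N}\bigl(\dd X_i+\upsilon\delta_0(\dd X_i)\bigr)
$$
on non-negative configurations that vanish outside $\Lambda_N$. The potential $\V\not\equiv0$ is convex and increasing, with $\V(0)=0$ and $\limsup_{x\to\infty}\V(2x)/\V(x)<\infty$. The choice $\V(x)=x$ models critical prewetting. The wall free energy and the wetting point are
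$$
f(\upsilon)=\lim_{N\to\infty}|\Lambda_N|^{-1}\log\frac{Z_{N,+,0,\upsilon}}{Z_{N,+,0,0}},\qquad \uc=\sup\{\upsilon:f(\upsilon)=0\}.
$$
In the Gaussian case $\U(x)=x^2/2$, one has $\uc>0$ for $d=2$~\cite{CV} and $\uc=0$ for $d\geq3$~\cite{BDZ}.

Let $\bar X=|\Lambda_N|^{-1}\sum_iX_i$. The main theorem of~\cite{Ve04} states that, if $\upsilon<\uc$ or $\upsilon=0$, then $\bar X$ lies between two constant multiples of $|\log\lambda|$ when $d=2$, and of $|\log\lambda|^{1/2}$ when $d\geq3$. Exact constants are known in related Gaussian problems, such as repulsion by a wall~\cite{BDG} and confinement between two walls~\cite{Sa07,Sa09}. For general $\U$, the repulsion estimates of~\cite{DG} give orders of magnitude. We know of no sharp result for the present model, and of none that covers $\upsilon=\uc$ when $d=2$. (The Ising problem also raised in~\cite{Ve04} was solved in~\cite{IOSV}.)

We define a height $\cH=\cH_\lambda$ as follows. If $d=2$, let $g=g(\U)$ be the constant of Belius and Wu~\cite{BW}, for which the maximum of the free interface in $\Lambda_R$ is asymptotic to $2\sqrt g\log R$. If $d\geq3$, introduce the nonlinear capacity
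$$
\cC(t)=\inf\{\Phi(u): u\text{ finitely supported on }\mathbb Z^d,\ u_0=t\},
$$
which is convex and comparable to $t^2$. Then
$$
\cH_\lambda=\sqrt g\,|\log\lambda|\quad(d=2),\qquad\qquad \cC(\cH_\lambda)=|\log\lambda|\quad(d\geq3).
$$
Put $\mathsf a=1$, except in one case: $\mathsf a=1/2$ if $d=2$, $\upsilon=\uc>0$ and $\U$ is not $x^2/2$.

\begin{theorem}\label{thm_main}
Let $d\geq2$, $0\leq\upsilon\leq\uc$ and $0<\epsilon<1/2$. There is $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$ and $N\geq\lambda^{-2}$,
$$
\mathrm{P}_{N,+,\lambda,\upsilon}\bigl(\bar X\notin[(\mathsf a-\epsilon)\cH_\lambda,(1+\epsilon)\cH_\lambda]\bigr)\leq\exp\bigl\{-\tfrac\epsilon2\,\lambda\V(\cH_\lambda)\,|\Lambda_N|\bigr\}.
$$
\end{theorem}

\begin{corollary}\label{cor}
For $\lambda$ small enough, and every $i\in\Lambda_N$ at sup-distance at least $3\lambda^{-2}$ from $\Lambda_N^{\rm c}$,
$$
(\mathsf a-\epsilon)\cH_\lambda\leq\mathrm E_{N,+,\lambda,\upsilon}(X_i)\leq(1+\epsilon)\cH_\lambda .
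$$
\end{corollary}

\begin{remark}
To leading order the height depends neither on $\V$ nor, when $\mathsf a=1$, on $\upsilon$. For $\U(x)=x^2/2$ it is $|\log\lambda|/\sqrt{2\pi}$ if $d=2$, and $(2G_d|\log\lambda|)^{1/2}$ if $d\geq3$, where $G_d=(-\Delta)^{-1}(0,0)$ and $\Delta u_i=\sum_{j\sim i}(u_j-u_i)$.
\end{remark}

\begin{remark}
We expect the theorem to hold with $\mathsf a=1$ in the exceptional case too, but we have not proved this. Our sharp argument at $\uc$ uses Gaussian domination and Gaussian computations.
\end{remark}

\subsection{Some additional results about the wetting transition}
To reach $\upsilon=\uc$ we must bound $f$ just above $\uc$. For $d=2$ the behavior of $f$ there is listed as an open problem in~\cite{Ve09}, and Giacomin and Lacoin point out in~\cite[Section~2.2]{GL} that a first order transition had not been excluded. Renormalization arguments predict an essential singularity~\cite{FH}. Infinite order is known for a Gaussian model with $d\geq3$~\cite{GL}. See~\cite{CGL} for the wetting point of the integer-valued SOS model.

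\begin{theorem}\label{thm_order}
Let $d=2$ and suppose that $\uc>0$.
\begin{enumerate}
\item There is $C<\infty$ such that $f(\uc+s)\leq Cs^2$ for all small $s>0$.
\item If $\U(x)=x^2/2$, then $f(\uc+s)=o(s^k)$ as $s\searrow0$, for every $k$.
\end{enumerate}
\end{theorem}
Since $f$ is convex in $\log\upsilon$, the density of pinned sites is $O(\upsilon-\uc)$ as $\upsilon\searrow\uc$, and it vanishes at $\uc$. The transition is therefore continuous. The next theorem extends~\cite{BDZ} to non-Gaussian interactions.

\begin{theorem}\label{thm_none}
If $d\geq3$, then $\uc=0$ for every $\U$.
\end{theorem}

\begin{remark}
Let $d=2$. Corollary~\ref{cor} with $\lambda=2N^{-1/2}$, together with monotonicity in $\lambda$, gives $\mathrm E_{N,+,0,\upsilon}(X_0)\geq c\log N$ for all $\upsilon\leq\uc$ and large $N$. This was asked for in~\cite{Ve09}.
\end{remark}

The proofs rest on an integration by parts at the wall, a lattice form of the classical contact theorem for fluids. It writes the force exerted by the wall as a product of two factors, and FKG inequalities make each factor monotone, although the measure is not log-concave. For the first part of Theorem~\ref{thm_order} we derive from this a differential inequality, in the spirit of~\cite{AB}.

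\section{Proofs}
The standard facts (A1)--(A5) are stated in the appendix. Constants may depend on $d,\U,\V$ and on a compact range for $\upsilon$. We write $\cE(u)=\sum_{\langle i,j\rangle}(u_i-u_j)^2$, and ignore integer parts.

\subsection{Preliminaries}\label{sec_prelim}
We work mostly with $\V(x)=x$ and $\lambda>0$ on the torus $T=(\mathbb Z/(2N+2)\mathbb Z)^d$, of volume $n$. Denote the measure by $\mu=\mu_{\lambda,\upsilon}$ and its partition function by $Z^T_{\lambda,\upsilon}$. Asymptotic statements about $\mu$ refer to $N\to\infty$ followed by $\lambda\to0$, unless we say otherwise. Let
$$
h=\mu(X_0),\quad\rho=\mu(X_0=0),\quad S_i=\sum_{j\sim i}\U'(X_j),\quad M=\mu(S_0\,|\,X_0=0).
$$
Let $p_i(X)$ be the density at $0^+$ of $X_i$ given the other heights. It is a bounded decreasing function of those heights. With $p=\mu(p_0)$ we have $\rho=\upsilon p$.

\subsubsection{The contact identity}
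Suppose that a measure $\pi$ has the same conditional law at $i$ as $\mu$. Integrating by parts on $\{X_i>0\}$, and using $\partial_i\Phi=-S_i$ on $\{X_i=0\}$, we get
\begin{equation}\label{ibp}
\pi(\partial_i\Phi+\lambda)=\pi(X_i=0)\,\bigl(\upsilon^{-1}+\lambda-\pi(S_i\,|\,X_i=0)\bigr).
\end{equation}
For $\upsilon=0$ the right side is to be read as $\pi(p_i)$. Since $\sum_i\partial_i\Phi=0$, translation invariance gives, for every $N$,
\begin{equation}\label{contact}
p=\lambda\quad(\upsilon=0),\qquad \rho\,y=\lambda\ \text{ with }\ y=\upsilon^{-1}+\lambda-M\quad(\upsilon>0).
\end{equation}
In particular $p\geq c\lambda$, and $M\leq\upsilon^{-1}+\lambda$.

For $\upsilon>0$, $i\neq0$ and $a\geq0$, define
$$
\rho_i(a)=\mu(X_i=0\,|\,X_0=a),\qquad M_i(a)=\mu(S_i\,|\,X_i=0,X_0=a),
$$
and let $F_i(a)=\rho_i(a)(\upsilon^{-1}+\lambda-M_i(a))$. By (A1), $\rho_i$ decreases and $M_i$ increases with $a$, while $\rho_i(0)\geq\rho$ and $M_i(0)\leq M$. Hence
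\begin{equation}\label{Fmon}
F_i^+\text{ is non-increasing},\qquad F_i(0)\geq\lambda,\qquad \mu(F_i(X_0))=\lambda .
\end{equation}
Summing~\eqref{ibp} under $\mu(\cdot\,|\,X_0=a)$ gives
\begin{equation}\label{Fsum}
\sum_{i\neq0}(F_i(a)-\lambda)=-\mu(\partial_0\Phi\,|\,X_0=a).
\end{equation}
At $a=0$ both sides equal $M$.

\subsubsection{Two estimates without a wall}
Let $P_R^\eta$ be the Gibbs measure in $\Lambda_R$ with energy $\Phi$ and boundary condition $\eta$, without wall, pinning or external potential.

\begin{lemma}\label{lem_depth}
Let $d=2$, $0<\theta<1/4$ and $r=R^{1-\theta}$. Uniformly in $\|\eta\|_\infty\leq(\log R)^3$, with $P_R^\eta$-probability tending to $1$,
$$
\bigl|\max_{\Lambda_r}\phi-\phi_0-2\sqrt g\log R\bigr|\leq C\sqrt\theta\log R .
$$
\end{lemma}
\begin{proof}
By (A4), changing $\eta$ within this class changes $\max_{\Lambda_r}\phi-\phi_0$ by at most $1$ in a suitable coupling. So we may take $\eta=0$. By (A2), the variable is then within $o(\log R)$ of its mean $\mathsf d$ with high probability. The upper bound follows from (A3).

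For the lower bound, consider $P^0_{R'}$ with $R'=R^{1+\theta}$. Condition on the exterior of a box $z+\Lambda_R\subset\Lambda_{R'}$. The preceding remarks and (A2) show that $\max_{z+\Lambda_r}\phi$ has mean at most $\mathsf d+o(\log R)$. We cover $\Lambda_{R'-R}$ by $CR^{4\theta}$ boxes $z+\Lambda_r$. By (A2) and a union bound, the maximum over $\Lambda_{R'-R}$ is at most $\mathsf d+C\sqrt\theta\log R$ with high probability.

The other $O(R^{2+\theta})$ sites lie within distance $R+1$ of the boundary. Each exceeds $(1+\theta/2)2\sqrt g\log R$ with probability at most $R^{-2-2\theta+o(1)}$. This follows from (A3), or from (A2) when the distance is less than a small power of $R$. So with high probability none of them does. But the overall maximum is $(1+\theta+o(1))2\sqrt g\log R$ by (A3). It is thus attained in $\Lambda_{R'-R}$, which bounds $\mathsf d$ from below.
\end{proof}

\begin{lemma}\label{lem_cut}
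Let $d\geq3$ and $0<\theta<1/2$. There are a finitely supported $\chi:\mathbb Z^d\to[0,1-\theta]$ with $\chi_0=1-\theta$, and a quadratic form $\cQ\geq0$ in finitely many heights, such that
$$
\Phi(\chi u)+\Phi((1-\chi)u)\leq\Phi(u)+C\theta\cQ(u),\qquad\cQ(u)\leq C\cE(u)
$$
for all finitely supported $u$. The constant $C$ does not depend on $\theta$.
\end{lemma}
\begin{proof}
Take $\chi_i=(1-\theta)(1-\theta\log(1+|i|))^+$. Let $\cQ(u)$ be the sum of $(u_i-u_j)^2+(u_i^2+u_j^2)/(1+|i|)^2$ over the bonds meeting the support of $\chi$. The second bound is Hardy's inequality. For the first, write $\chi_iu_i-\chi_ju_j=\chi_i(u_i-u_j)+(\chi_i-\chi_j)u_j$, and likewise for $1-\chi$. Then use $|\chi_i-\chi_j|\leq C\theta/(1+|i|)$ and the inequalities
$$
\U(a+b)\leq\U(a)+c_+|ab|+c_+b^2/2,\qquad\U(\chi_ia)+\U((1-\chi_i)a)\leq\U(a).
$$
\end{proof}

We shall also use that $\cC((1+\epsilon)t)\geq(1+\epsilon)\cC(t)$ and $|\cC((1\pm\theta)t)-\cC(t)|\leq C\theta t^2$. Both follow from convexity and $\cC(t)\asymp t^2$.

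\subsubsection{Upper bound on the height}
\begin{lemma}\label{lem_up}
For all $\upsilon\geq0$, we have $h\leq(1+o(1))\cH$ and $\mu(X_0\geq x)\leq Ce^{-cx/\cH}$.
\end{lemma}
\begin{proof}
By (A1) we may take $\upsilon=0$. The law of $X_0$ is then log-concave, so the second claim follows from the first. Let $t=(1+\epsilon)\cH$ and $m^2=\lambda|\log\lambda|^{-10}$. Let $Q$ be the measure on $\mathbb R^T$ with density $\exp\{-\Phi(\phi)-\frac12m^2\|\phi\|_2^2\}/Z^Q$. We claim that, for small $\theta$ and $K=\lambda^{-(1+\theta)/d}$,
\begin{equation}\label{Qmax}
Q(\max_{\Lambda_K}\phi\leq t)\geq1/2 .
\end{equation}

Let $d=2$ and $R=\lambda^{-1/2}$. By (A2), with high probability the values $\eta$ on the boundary of $\Lambda_R$ are bounded by $(\log R)^3$. In that case $m^2\sum_{\Lambda_R}\phi_i^2$ has $P^\eta_R$-mean $o(1)$, so the conditional law in $\Lambda_R$ is within $o(1)$ of $P_R^\eta$ in total variation. By Lemma~\ref{lem_depth} and (A2), the $Q$-mean of $\max_{\Lambda_r}\phi$ is at most $(1+C\sqrt\theta)\cH$. A union bound over $CR^{4\theta}$ translates of $\Lambda_r$, using (A2), gives~\eqref{Qmax}.

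Let $d\geq3$. Cutting $\phi$ off at distance $1/m$ shows that $\cQ(\phi)\leq C(\cE(\phi)+m^2\|\phi\|_2^2)$. We apply (A2) to $\sqrt\cQ$, whose mean is at most $C_\theta$. This gives $Q(\cQ>At^2)\leq e^{-2\cC(t)}$ for large $t$, with $A$ independent of $\theta$. On $\{\phi_0\geq t,\ \cQ\leq At^2\}$, Lemma~\ref{lem_cut} yields
$$
\Phi(\phi)\geq\Phi((1-\chi)\phi)+\cC(t)-C\theta t^2 .
$$
The change of variables $\phi\mapsto(1-\chi)\phi$ decreases $\|\phi\|_2$, and its Jacobian depends only on $\theta$. Hence $Q(\phi_0\geq t)\leq C_\theta e^{-\cC(t)+C\theta t^2}$. As $\cC(t)\geq(1+\epsilon)|\log\lambda|$, a union bound gives~\eqref{Qmax}.

By~\eqref{Qmax}, symmetry and FKG, $Q(\phi\geq-t\text{ on }T)\geq2^{-Cn/K^d}\geq e^{-m^2n}$. The spatial average $\bar\phi$ is a centered Gaussian of variance $1/(m^2n)$, so $Q(\bar\phi>2)\leq e^{-2m^2n}$. Write $\dd\phi=\dd\bar\phi\,\dd\phi^\circ$ with $\phi^\circ=\phi-\bar\phi$, and let $Z^\circ=\int e^{-\Phi}\dd\phi^\circ$. By (A2), $\|\phi^\circ\|_2^2$ has mean at most $Cn|\log m'|$ at any mass $m'\leq m$. Integrating in $m'^2$ gives $Z^Q\geq Z^\circ e^{-Cm^2|\log m|n}$. Substituting $X=\phi+t$, we obtain
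$$
Z^T_{\lambda,0}\geq e^{-\lambda n(t+2)}Z^Q\,Q(\phi\geq-t,\ \bar\phi\leq2)\geq Z^\circ e^{-\lambda n(t+3)}.
$$
The configurations with average at least $x$ contribute at most $Z^\circ e^{-\lambda nx}/(\lambda n)$ to $Z^T_{\lambda,0}$. Therefore $h\leq t+4$.
\end{proof}

\subsubsection{The free energy}
Let $Z_{N,\lambda,\upsilon}$ denote $Z_{N,+,\lambda,\upsilon}$ for $\V(x)=x$, and let $\psi_N(\lambda,\upsilon)=n^{-1}\log Z^T_{\lambda,\upsilon}$.

\begin{lemma}\label{lem_fe}
The limit $\psi(\lambda,\upsilon)=\lim_N|\Lambda_N|^{-1}\log Z_{N,\lambda,\upsilon}$ exists for small $\lambda\geq0$. For small $\lambda>0$ and all $N\geq1$, both $\psi_N$ and $|\Lambda_N|^{-1}\log Z_{N,\lambda,\upsilon}$ are within $C|\log\lambda|/N$ of $\psi$, and
$$
0\leq\log(Z_{N,0,\upsilon}/Z_{N,\lambda,\upsilon})\leq C\lambda|\log\lambda|\,|\Lambda_N| .
$$
\end{lemma}
\begin{proof}
Fix the heights on a set $\Sigma\subset T$ to $0$, one site at a time. Each step multiplies the partition function by the expectation of some $p_i$, conditioned on the previous zeros. By (A1), the total factor lies in
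\begin{equation}\label{grid}
[(c\lambda)^{|\Sigma|},\,C^{|\Sigma|}].
\end{equation}
Apply this to a grid that cuts a torus of side $k(2N+2)$ into $k^d$ copies of $\Lambda_N$. Comparing two values of $N$ through a common multiple proves convergence for $\lambda>0$, at the stated rate.

The last bound follows by integrating the mean height in $\lambda$. Indeed, the field in the box is dominated by the field on any larger torus, to which Lemma~\ref{lem_up} applies. This bound also gives convergence at $\lambda=0$.
\end{proof}

Thus $f(\upsilon)=\psi(0,\upsilon)-\psi(0,0)$, and $f(\uc)=0$ by continuity. The function $\psi_N$ is convex in $\log\upsilon$, with derivative $\rho$. So for $0<s\leq1$ and large $N$,
\begin{equation}\label{rho}
s\rho\leq f(\upsilon e^s)+C\lambda|\log\lambda| .
\end{equation}

\subsubsection{Few contacts force a large height}
\begin{lemma}\label{lem_low}
Let $0<\gamma\leq1$. Suppose either that $d=2$ and $p\leq\lambda^\gamma$, or that $d\geq3$, $\upsilon=0$ and $\gamma=1$. Then $\mu(X_0\geq(\gamma-\epsilon)\cH)\to1$ for every $\epsilon>0$.
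\end{lemma}
\begin{proof}
\textit{Dimension $2$.} Let $R=\lambda^{-\gamma(1-\theta)/2}$, let $\eta$ be the field outside $\Lambda_R$, and let $\cV=\{X>0\text{ on }\Lambda_R\}$. Then $\mu(\cV^{\rm c})\leq\upsilon p|\Lambda_R|\to0$. By Lemma~\ref{lem_up}, with high probability $\eta\leq(\log R)^3$ on the boundary of $\Lambda_R$.

Given $\eta$ and $\cV$, the field has law $Q^\eta(\cdot\,|\,X\geq0)$, where $Q^\eta$ is $P_R^\eta$ tilted by $e^{-\lambda\sum X_i}$. As $\lambda^2R^4\to0$, (A2) shows that $Q^\eta$ is within $o(1)$ of $P_R^\eta$ in total variation.

The function $\Psi(x)=Q^\eta(\min_{\Lambda_R}X\geq x)$ is log-concave by Pr\'ekopa's theorem. The quantity $\zeta=-\Psi'(0)/\Psi(0)$ is the sum over $i\in\Lambda_R$ of the densities of $X_i$ at $0^+$, given $\eta$ and $\cV$. Hence $\mu(\zeta1_\cV)\leq p|\Lambda_R|\leq C\lambda^{\gamma\theta}$, and $\zeta\leq1/\log R$ with high probability.

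By (A2), $\Psi$ falls from $3/4$ to $1/2$ over an interval of length at most $C\sqrt{\log R}$. If $\Psi(0)\leq1/2$, concavity of $\log\Psi$ would give $\zeta\geq c/\sqrt{\log R}$. So $\Psi(0)>1/2$ with high probability, and the conclusion of Lemma~\ref{lem_depth}, applied to $-X$, survives the conditioning on $X\geq0$. We obtain, with high probability,
$$
X_0\geq X_0-\min_{\Lambda_r}X\geq(1-C\sqrt\theta)\,2\sqrt g\log R\geq(\gamma-C\sqrt\theta)\cH .
$$

\textit{Dimension $d\geq3$.} Let $t=(1-\epsilon/2)\cH$. Lemma~\ref{lem_cut} and a truncation give $v$ with $0\leq v\leq t$, $v_0=t$ and $\Phi(v)\leq\cC(t)+C\theta t^2$. Its support lies in a box $\Lambda_K$ that depends only on $\theta$.

Consider the field in $\Lambda_K$ with the wall, boundary condition $t$ and $\lambda=0$. Integrating over $X_k\in t-v_k+[0,1]$, $k\neq0$, shows that the density of $X_0$ at $0^+$ is at least $e^{-\Phi(v)-C_Kt}$. By~\eqref{contact} and (A1),
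$$
\lambda=p\geq\mu(X\leq t\text{ on }\partial\Lambda_K)\,e^{-\cC(t)-C\theta t^2-C_Kt}.
$$
Since $\cC(t)\leq(1-\epsilon/2)|\log\lambda|$, the probability on the right tends to $0$ if $\theta$ is small. Finally, integration by parts gives $\mu(X_i(\partial_i\Phi+\lambda))=1$. Summing over $i$ yields $c_-\mu(\cE(X))\leq n$. So the gradients are bounded in $L^2$, and $\max_{\partial\Lambda_K}X-X_0$ is bounded in probability.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_main} and its corollary}
We use Theorems~\ref{thm_order} and~\ref{thm_none}, whose proofs do not rely on this subsection. They show that
\begin{equation}\label{pbound}
p\leq\lambda^{\mathsf a-o(1)}.
\end{equation}
Indeed, if $\upsilon=0$ this is~\eqref{contact}, and this case covers $d\geq3$. If $0<\upsilon<\uc$, use~\eqref{rho} with a small fixed $s$. If $\upsilon=\uc>0$, use~\eqref{rho} with $s=\lambda^{1/2}$ for general $\U$, and with $s=\lambda^{1/k}$, $k$ large, in the Gaussian case.

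Lemma~\ref{lem_low} now gives $h\geq(\mathsf a-o(1))\cH$. Since $h=-\partial_\lambda\psi_N$ decreases with $\lambda$, we get $\psi(0,\upsilon)-\psi(\lambda,\upsilon)\geq(\mathsf a-o(1))\lambda\cH$.

Set $\lambda_1=\lambda\V(\cH)$ and $\lambda_2=\lambda/|\log\lambda|$. Both $\cH_{\lambda_1}$ and $\cH_{\lambda_2}$ are asymptotic to $\cH$. Using $Z_{N,0,\upsilon}\geq Z_{N,\lambda^2,\upsilon}$ and Lemma~\ref{lem_fe}, we obtain for $N\geq\lambda^{-2}$
\begin{equation}\label{Zlin}
\log(Z_{N,0,\upsilon}/Z_{N,\lambda_1,\upsilon})\geq(\mathsf a-o(1))\lambda_1\cH|\Lambda_N| .
\end{equation}

Under $\mu_{\lambda_2,0}$, Lemmas~\ref{lem_up} and~\ref{lem_low} show that $X_0/\cH\to1$ in probability, with uniform exponential tails. The assumptions on $\V$ give $\V(x\cH)\leq C(1+x)^C\V(\cH)$ and $\V((1+\epsilon)\cH)\leq(1+C\epsilon)\V(\cH)$. Hence $\mu_{\lambda_2,0}(\V(X_0))\leq(1+o(1))\V(\cH)$. Jensen's inequality, under the measure in the box with potential $\lambda_2x$, and (A1) give
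$$
\log Z_{N,+,\lambda,\upsilon}\geq\log Z_{N,\lambda_2,\upsilon}-(1+o(1))\lambda_1|\Lambda_N|\geq\log Z_{N,0,\upsilon}-(1+o(1))\lambda_1|\Lambda_N| .
$$
The last step uses Lemma~\ref{lem_fe} and $\V(\cH)\to\infty$.

For $x\geq1$, convexity shows that $\sum_i\V(X_i)\geq x\V(\cH)|\Lambda_N|$ on $\{\bar X\geq x\cH\}$. Therefore
\begin{equation}\label{uptail}
\mathrm P_{N,+,\lambda,\upsilon}(\bar X\geq x\cH)\leq e^{-(x-1-o(1))\lambda_1|\Lambda_N|}.
\end{equation}
In the other direction, by~\eqref{Zlin},
$$
\mathrm P_{N,+,\lambda,\upsilon}(\bar X\leq(\mathsf a-\epsilon)\cH)\leq e^{(\mathsf a-\epsilon)\lambda_1\cH|\Lambda_N|}\frac{Z_{N,\lambda_1,\upsilon}}{Z_{N,+,\lambda,\upsilon}}\leq e^{-(\epsilon-o(1))\lambda_1\cH|\Lambda_N|}.
$$
This proves the theorem.

For the corollary, the theorem and~\eqref{uptail} place $\mathrm E_{k,+,\lambda,\upsilon}(\bar X)$ between $(\mathsf a-o(1))\cH$ and $(1+o(1))\cH$ for $k\geq\lambda^{-2}$. By (A1), the mean height at a site increases with the domain. For $k=\lceil\lambda^{-2}\rceil$ we have $\Lambda_k-j\subset\Lambda_N-i$ for all $j\in\Lambda_k$, which gives the lower bound. As $k\to\infty$, the reverse inclusion holds for a proportion $1-o(1)$ of the sites $j$, which gives the upper bound. \ \rule{0.5em}{0.5em}

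\subsection{Proof of Theorems~\ref{thm_order} and~\ref{thm_none}}
\subsubsection{Dimensions three and higher}
Suppose that $0<\upsilon<\uc$. On $(0,\infty)$, the density of $X_0$ starts at $p$ and has logarithmic derivative $-\mu(\partial_0\Phi\,|\,X_0=a)-\lambda$. By~\eqref{Fmon} and~\eqref{Fsum}, this derivative is at most $M-\lambda\leq1/\upsilon$. Hence $\mu(X_0\leq b)\leq\rho e^{b/\upsilon}$. Taking $b=2h$ and using Lemma~\ref{lem_up}, we get $\rho\geq\frac12\exp\{-C|\log\lambda|^{1/2}\}$. But~\eqref{rho} gives $\rho\leq C\lambda|\log\lambda|$. This contradiction proves Theorem~\ref{thm_none}. \ \rule{0.5em}{0.5em}

\subsubsection{Continuity of the transition}
Let $d=2$ and $\uc\leq\upsilon\leq e\uc$. Let $\Sigma=T\setminus\Lambda_N$ and, for $t>0$,
$$
\pi=\mu(\cdot\,|\,X>t\text{ on }\Sigma),\qquad W(t,\upsilon)=\log\bigl(Z^T_{\lambda,\upsilon}\,\mu(X>t\text{ on }\Sigma)\bigr).
$$
We first show that, for all $N\geq1$ and $0<\lambda\leq1$,
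\begin{equation}\label{diffineq}
-\partial_tW\geq\frac cN\,\upsilon\,\partial_\upsilon W .
\end{equation}

Write $\hat\rho_i=\pi(X_i=0)$ and, for $i\in\Lambda_N$, $\hat M_i=\pi(S_i\,|\,X_i=0)$. Integration by parts gives $\sum_{i\in\Sigma}\pi(\partial_i\Phi+\lambda)=-\partial_tW$. We add~\eqref{ibp} over $\Lambda_N$ and use $\sum_i\partial_i\Phi=0$. Since $\hat\rho_iy\leq\rho y=\lambda$,
\begin{equation}\label{force}
-\partial_tW=\lambda n-\sum_{i\in\Lambda_N}\hat\rho_i\bigl(y-(\hat M_i-M)\bigr)\geq\sum_{i\in\Lambda_N}\hat\rho_i(\hat M_i-M).
\end{equation}
For $j\sim i$, let
$$
q=\mu(X_j=0\,|\,X_i=0),\qquad\beta=\mu(\U'(X_j)\,|\,X_i=0,X_j>0),
$$
and let $q_{ij}=\pi(X_j=0\,|\,X_i=0)$. Then $M=4(1-q)\beta$. By (A1), $q_{ij}\leq q$ and $\hat M_i\geq\beta\sum_{j\sim i}(1-q_{ij})$. Therefore
$$
\hat\rho_i(\hat M_i-M)\geq\beta\sum_{j\sim i}\bigl(q\hat\rho_i-\pi(X_i=X_j=0)\bigr).
$$
Now $\pi(X_i=X_j=0)\leq q\min(\hat\rho_i,\hat\rho_j)$. So the last sum in~\eqref{force} is at least $\beta q\sum_{\langle i,j\rangle}|\hat\rho_i-\hat\rho_j|$. Every horizontal line meets $\Sigma$, where $\hat\rho$ vanishes. The sum is thus at least
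$$
\frac{\beta q}{N+1}\sum_i\hat\rho_i=\frac{\beta q}{N+1}\,\upsilon\,\partial_\upsilon W .
$$

It remains to bound $\beta$ and $q$ from below. Setting all neighbors of $j$ to $0$ shows that $\beta\geq c$. For $q$, condition on $X_0=0$ and let $j\sim0$. Since $M\leq\upsilon^{-1}+1$, the mean of $X_j$ is bounded. Since $F_j(0)\geq\lambda$, the mean of $\sum_{k\sim j}\U'(X_k-X_j)$ is non-positive. As $\U'(X_k-X_j)\geq c_-X_k-c_+X_j$, the neighbors of $j$ have bounded means as well. They are then all at most $C$ with probability at least $1/2$, so $q\geq c$. This proves~\eqref{diffineq}.

Fix $0<s\leq1$. By~\eqref{diffineq}, the function $s'\mapsto W(1+Ns'/c,\uc e^{s'})$ is non-increasing. Take $\lambda=N^{-2}$, $t=1+Ns/c$ and $\upsilon=\uc e^s$. By Lemma~\ref{lem_fe}, as $N\to\infty$,
\begin{equation}\label{Wup}
W(t,\upsilon)\leq\log Z^T_{\lambda,\uc}=n(\psi(0,0)+o(1)).
\end{equation}

To bound $W$ from below, let $k=N/2$ and pin all sites of $\Lambda_{k+1}\setminus\Lambda_k$. Let $P$ be the measure on $B=T\setminus\Lambda_{k+1}$ with energy $\Phi$ alone and zero boundary condition, and let $Z_B$ be its partition function. By (A2), the event $E=\{\|\phi\|_\infty<(\log N)^2\}$ has $P(E)\geq1/2$. Choose $\tau$ vanishing off $B$, with $(\log N)^2\leq\tau\leq CN$ on $B$ and $\tau\geq t+(\log N)^2$ on $\Sigma$. A linear ramp achieves this with $\cE(\tau)\leq Cs^2n+o(n)$.

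We have $\Phi(\phi+\tau)+\Phi(\phi-\tau)\leq2\Phi(\phi)+c_+\cE(\tau)$. As in~\cite{Pf}, the Cauchy--Schwarz inequality gives
$$
P(E+\tau)\geq P(E+\tau)P(E-\tau)\geq\tfrac14e^{-c_+\cE(\tau)}.
$$
Configurations in $E+\tau$ are positive on $B$, exceed $t$ on $\Sigma$, and satisfy $\lambda\sum_BX_i=o(n)$. Hence
$$
W(t,\upsilon)\geq\log Z_{k,\lambda,\upsilon}+\log Z_B-Cs^2n-o(n).
$$
By~\eqref{grid}, $Z_{k,\lambda,0}Z_B\geq e^{-o(n)}Z^T_{\lambda,0}$. Lemma~\ref{lem_fe} then yields
$$
W(t,\upsilon)\geq n\bigl(\psi(0,0)+\tfrac14f(\upsilon)-Cs^2-o(1)\bigr).
$$
Comparison with~\eqref{Wup} gives $f(\uc e^s)\leq Cs^2$, the first part of Theorem~\ref{thm_order}. \ \rule{0.5em}{0.5em}

\subsubsection{The Gaussian case}
From now on $d=2$, $\U(x)=x^2/2$ and $\upsilon=\uc$. Thus $g=1/2\pi$. We put $\alpha=2/\sqrt g$, so that $\alpha^2g=4$.

\begin{lemma}\label{lem_conc}
For every $\epsilon>0$ there is $\theta>0$ such that $\mu(|X_0-h|\geq\epsilon\cH)\leq\lambda^\theta$ for small $\lambda$. Moreover, if $h\geq1$, then $\rho\leq\exp\{-(h-1)^2/(g|\log\lambda|+C)\}$.
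\end{lemma}
\begin{proof}
By (A1), $M$ decreases with $\lambda$. So $\lambda/\rho=y$ increases, and $\partial_\lambda\log\rho\leq1/\lambda$. With $Y=\sum_iX_i$, this reads
\begin{equation}\label{sumrule}
\mu(Y)-\mu(Y\,|\,X_0=0)=\sum_i\bigl(h-\mu(X_i\,|\,X_0=0)\bigr)\leq1/\lambda .
\end{equation}
All terms of the sum are non-negative. Let $K=|\log\lambda|^3$ and $\tilde X_i=\min(X_i,K)$. By (A1),
$$
\sum_i\cov(\tilde X_0,\tilde X_i)\leq\cov(\tilde X_0,Y)=\mu\bigl[(K-\tilde X_0)(\mu(Y)-\mu(Y\,|\,X_0))\bigr]\leq K/\lambda .
$$
The truncation is negligible by Lemma~\ref{lem_up}. So the average $\bar X_R$ over $\Lambda_R$, with $R=1/\lambda$, satisfies $\mu(|\bar X_R-h|)\leq\lambda^{1/3}$. By (A5), $X_0-\bar X_R$ is sub-Gaussian with variance $g\log R+C$. The first claim follows.

Now take $R=\lambda^{-1/2}$. By~\eqref{sumrule}, $\mu(\bar X_R\,|\,X_0=0)\geq h-1$. For $z\geq0$, Jensen's inequality and (A5) give
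$$
\rho\,e^{z(h-1)}\leq\mu\bigl(e^{z(\bar X_R-X_0)}\bigr)\leq e^{z^2(g\log R+C)/2}.
$$
Optimizing in $z$ gives the second claim.
\end{proof}

\begin{lemma}\label{lem_crit}
$h\geq(1-o(1))\cH$.
\end{lemma}
\begin{proof}
Suppose that $h\leq(1-4\epsilon)\cH$ for arbitrarily small $\lambda$ and, for each such $\lambda$, arbitrarily large $N$. The first part of Theorem~\ref{thm_order} and~\eqref{rho} give $p\leq\lambda^{1/2-o(1)}$. By Lemma~\ref{lem_low}, the mean height at intensity $\lambda^3$ therefore exceeds $\cH=\cH_\lambda$. By continuity there is $\lambda'\in[\lambda^3,\lambda]$ at which the mean height is $h'=h+3\epsilon\cH$. Primes on $\mu,\rho_i,M_i,F_i$ refer to $\lambda'$.

Let $b=h+\epsilon\cH$. For $0<\delta<\min(\epsilon,1/10)$, choose an integer $r$ such that
$$
h'=(1+2\delta)\alpha g\log r+O(1).
$$
Then $\lambda^{-\epsilon}\leq r\leq\lambda^{-(1-\epsilon)/2}$. With $B=\Lambda_r\setminus\{0\}$, we shall prove incompatible bounds on
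$$
\Gamma=\sum_{i\in B}\mu'\bigl[1_{\{X_i=0\}}\,(M_i'(X_0)-M_i'(b))^+\bigr].
$$

\medskip\noindent\textit{Step 1: upper bound.} We claim that $\Gamma\leq\lambda^\theta$, where $\theta>0$ depends only on $\epsilon$ and may decrease from line to line. By~\eqref{Fmon} and~\eqref{Fsum},
$$
\sum_{i\in B}F_i(0)\leq M+\lambda|B|,\qquad\sum_{i\in B}(F_i(0)-F_i(a))\leq M+4a .
$$
All terms are non-negative, so $\sum_B|F_i(a)|\leq C(1+a)$. The same holds for $F_i'$.

If $F_i(b)>0$, then~\eqref{Fmon} gives
$$
\lambda\geq\mu(X_0\leq b)F_i(b)-\mu(|F_i(X_0)|;X_0>b).
$$
Summing over such $i$, and using Lemmas~\ref{lem_up} and~\ref{lem_conc}, we get $\sum_BF_i(b)^+\leq\lambda^\theta$.

For $a\geq b$, (A1) gives $\rho_i'(a)\leq\rho_i(b)$ and $M_i'(b)\geq M_i(b)$. Hence
$$
F_i'(a)\leq F_i(b)^+-\rho_i'(a)(M_i'(a)-M_i'(b)).
$$
We integrate this against the law of $X_0$ under $\mu'$. The range $a<b$ contributes at most $\lambda^\theta$, by Lemma~\ref{lem_conc} at $\lambda'$. Thus $0\leq\lambda'|B|=\sum_B\mu'(F_i'(X_0))\leq\lambda^\theta-\Gamma$, as claimed.

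\medskip\noindent\textit{Step 2: reduction to an isolated contact.} Let $r_1=r/(\log r)^2$. We keep only the sites $i$ with $r_1/4\leq|i|\leq r_1/2$. Let $\pi_i(a)$ be the density of $\mu'(X_i=0,X_0\in\dd a)$, and let $\cov_{i,a}$ denote covariance under $\mu'$ given $X_i=0$ and $X_0=a$.

We have $\partial_aM_i'(a)=\cov_{i,a}(S_i,S_0)\geq0$. Also $(\log\pi_i)'(a)\geq-4a-1$, so $\int_a^\infty\pi_i\geq c\pi_i(a)/(1+a)$. Fubini's theorem gives
\begin{equation}\label{Gamma}
\Gamma\geq\frac c{\log r}\sum_i\int_b^{2h'}\pi_i(a)\,\cov_{i,a}(S_i,S_0)\,\dd a .
\end{equation}

Let $\eta$ be the field outside $\Lambda_r$, let $w$ be its harmonic extension to $\Lambda_r$, and let $G$ be the Dirichlet Green function of $\Lambda_r$. Let $Q^\eta$ be the Gaussian measure with covariance $G$ and mean $\mathsf m=w-\lambda'G1$. Note that $w-1\leq\mathsf m\leq w$. Given $\eta$, the measure $\mu'$ has density $q^\eta/Z(\eta)$ with respect to $\prod_k(1_{\{X_k>0\}}\dd X_k+\upsilon\delta_0)$, where $q^\eta$ is the density of $Q^\eta$. With $\cV=\{X>0\text{ on }\Lambda_r\}$, it follows that $1/Z(\eta)\geq\mu'(\cV\,|\,\eta)$.

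Let $\kappa$ be the $Q^\eta$-density of $(X_i,X_0)$ at $(0,a)$, and let $\hat Q=Q^\eta(\cdot\,|\,X_i=0,X_0=a)$. For independent $X,X'$ with law $\hat Q$, put $D=X-X'$ and
$$
I=\tfrac12\,\mathrm E\bigl[S_i(D)S_0(D);\,X\geq0,X'\geq0\bigr].
$$
Thus $I$ is $\hat Q(X\geq0)^2$ times the covariance of $S_i$ and $S_0$ under $\hat Q(\cdot\,|\,X\geq0)$.

We decompose $\cov_{i,a}$ by conditioning on $\eta$ and on the set of pinned sites. The conditional means of $S_i$ and $S_0$ are increasing functions of the field, so their covariance is non-negative by (A1). So is each conditional covariance. Keeping only the case where $i$ is the sole pinned site of $\Lambda_r$, we get
\begin{equation}\label{isolated}
\pi_i(a)\,\cov_{i,a}(S_i,S_0)\geq\upsilon\,\mu'(1_\cV\,\kappa\,I).
\end{equation}

\medskip\noindent\textit{Step 3: typical boundary conditions.} Call $\eta$ good if
$$
1+\delta\leq\frac{w_0}{\alpha g\log r}\leq1+3\delta,\qquad\sum_{k\in\Lambda_r}e^{-\alpha(w_k-w_0)+\alpha^2G(k,k)/2}\leq r^4\log r .
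$$
For the Gaussian free field on $\mathbb Z^2$, and $k\in\Lambda_r$,
$$
\mathrm{var}(w_k-w_0)+G(k,k)=\mathrm{var}(X_k-w_0)\leq g\log r+C .
$$
By (A5), the sum in the definition of a good $\eta$ has $\mu'$-mean at most $Cr^4$. By (A5) and Lemma~\ref{lem_conc}, $w_0=h'+o(\log r)$ in probability. So $\eta$ is good with high probability. By (A5) again,
$$
\mu'\bigl(\cV^{\rm c},\ w_0\geq(1+\delta)\alpha g\log r\bigr)\leq Cr^4r^{-4(1+\delta)}.
$$
Hence $\mu'(\cV,\ \eta\text{ good})\to1$.

Fix a good $\eta$ and $a\in[w_0,w_0+1]$. This interval is contained in $[b,2h']$. As $w$ is non-negative and harmonic, $|w_k-w_0|\leq Cw_0r_1/r\leq1$ on $\Lambda_{r_1}$. Also $G(i,i)=g\log r+O(1)$ and $G(0,i)\asymp\log\log r$. It follows that
\begin{equation}\label{kappa}
\kappa\geq r^{-2(1+3\delta)^2-o(1)}.
\end{equation}

Let $K=(\log r)^{1/3}$. Choose $\tau\geq0$ equal to $K$ on $\Lambda_{r_1}\setminus\{0,i\}$, vanishing at $0$, at $i$ and outside $\Lambda_{2r_1}$, with $\cE(\tau)\leq CK^2$. We claim that
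\begin{equation}\label{positive}
\hat Q(X\geq-\tau)\geq1-e^{-c\delta K}.
\end{equation}
Since $a\geq\mathsf m_0$, the mean of $\hat Q$ satisfies $\hat{\mathsf m}_k\geq\mathsf m_k-\mathsf m_iG(k,i)/G(i,i)$.

For $k\notin\Lambda_{r_1}$, this is at least $w_k-C\log\log r$. The exponential Chebyshev inequality and the goodness of $\eta$ give
$$
\sum_{k\notin\Lambda_{r_1}}\hat Q(X_k<0)\leq(\log r)^Cr^4e^{-\alpha w_0}\leq(\log r)^Cr^{-4\delta}.
$$

On the shell $A_l=\{k\in\Lambda_{r_1}:2^l\leq|k-i|<2^{l+1}\}$, we have $\hat{\mathsf m}_k\geq(1+\delta)\alpha g\log2^l-C$. The centered field $\xi=\hat{\mathsf m}-X$ has variance at most $C(l+1)$ there. After subtracting its average over $i+\Lambda_{2^{l+1}}$, its variance is at most $g\log2^l+C$. Since $|A_l|\leq C4^l$, the mean of $\max_{A_l}\xi$ is at most $\alpha g\log2^l+C$. By (A2),
$$
\hat Q(\min_{A_l}X<-K)\leq e^{-c\delta^2l-c\delta K}.
$$
Summing over $l$ proves~\eqref{positive}.

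\medskip\noindent\textit{Step 4: lower bound.} The fields $D$ and $\Theta=X+X'$ are independent, and $\{X\geq0,X'\geq0\}=\{\Theta\geq|D|\}$. Given the absolute values $|D|$, the signs of $D$ form a ferromagnetic Ising model without external field. By the first Griffiths inequality,
$$
\Xi=\mathrm E\bigl[S_i(D)S_0(D)\,\big|\,|D|\bigr]\geq0 .
$$
Moreover $2I=\mathrm E[\Xi;\Theta\geq|D|]$. We have $\mathrm E\,\Xi^2\leq C$, because $D$ vanishes at $0$ and $i$. The Schur complement formula for the precision matrix of $(X_0,X_i)$ under $Q^\eta$ gives
$$
\mathrm E\,\Xi=\frac{2G(0,i)}{G(0,0)G(i,i)-G(0,i)^2}\geq\frac c{(\log r)^2}.
$$
By~\eqref{positive} and Cauchy--Schwarz, $\mathrm E[\Xi;\Theta+2\tau\geq|D|]\geq\frac12\mathrm E\,\Xi$.

The law of $\Theta+2\tau$ has a density $\mathcal R(\Theta)$ with respect to that of $\Theta$, and $\mathrm E\,\mathcal R^2=e^{2\cE(\tau)}$. Since $\mathcal R$ and $\Xi$ are independent,
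$$
\tfrac12\mathrm E\,\Xi\leq\mathrm E[\Xi\,\mathcal R;\Theta\geq|D|]\leq(2I)^{1/2}(\mathrm E\,\Xi)^{1/2}e^{\cE(\tau)}.
$$
As $\cE(\tau)=o(\log r)$, we conclude that $I\geq r^{-o(1)}$.

There are $r^{2-o(1)}$ admissible sites $i$. Combining this with \eqref{Gamma}, \eqref{isolated} and~\eqref{kappa}, we obtain $\Gamma\geq r^{-15\delta}\geq\lambda^{8\delta}$. This contradicts Step~1 once $8\delta<\theta$.
\end{proof}

We can now prove the second part of Theorem~\ref{thm_order}. Fix $0<\epsilon<1$. Lemmas~\ref{lem_conc} and~\ref{lem_crit} give $\rho\leq\lambda^{1-\epsilon}$ at $\uc$, that is, $y\geq\lambda^\epsilon$. Put $s=\frac12\uc^2\lambda^\epsilon$. Since $M$ decreases with $\upsilon$, the definition of $y$ shows that $y\geq\lambda^\epsilon/2$ for all $\upsilon\in[\uc,\uc+s]$. By~\eqref{contact}, $\rho\leq2\lambda^{1-\epsilon}$ on this interval. Integrating in $\upsilon$ gives $\psi(\lambda,\uc+s)-\psi(\lambda,\uc)\leq C\lambda$. By Lemma~\ref{lem_fe},
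$$
f(\uc+s)\leq C\lambda|\log\lambda|\leq C_\epsilon\,s^{1/\epsilon}|\log s|
$$
for all small $s$. As $\epsilon$ is arbitrary, the proof is complete. \ \rule{0.5em}{0.5em}

\appendix
\section{Some tools}
\begin{itemize}
\item[(A1)] \textit{FKG and Holley inequalities} (see~\cite[Appendix~B]{Gi}). A measure proportional to $e^{-\Phi}\prod_i\nu_i(\dd X_i)$ is positively associated. It increases stochastically when the $\nu_i$ increase in the likelihood ratio order. In particular, it increases when we lower $\lambda$ or $\upsilon$, raise a prescribed height, or condition on $X_i>t$. For non-negative fields, it decreases when we condition on $X_i=0$.

\item[(A2)] \textit{Concentration}~\cite{BL,Le}. Suppose that a probability measure on a Euclidean space has density $e^{-J}$, with $\mathrm{Hess}\,J\geq A>0$. If $\langle\nabla F,A^{-1}\nabla F\rangle\leq\sigma^2$, then $\mathrm{var}(F)\leq\sigma^2$ and $\mathrm Ee^{z(F-\mathrm EF)}\leq e^{z^2\sigma^2/2}$. We use $A=c_-(-\Delta)$, possibly with a mass. For a height, or a maximum of heights, $\sigma^2$ may be taken to be the largest relevant diagonal entry of $A^{-1}$.

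\item[(A3)] \textit{The maximum}~\cite[Theorems~1.1 and~1.4]{BW}. Let $d=2$. Under $P_R^0$, $\max\phi/\log R\to2\sqrt g$ in $L^2$. Let $\ell$ be the distance from $v$ to the boundary. For any fixed $C$ and $0<u<C\log\ell$,
$$
P_R^0(\phi_v\geq u)\leq\exp\{-u^2/(2g\log\ell)+o(\log\ell)\}.
$$

\item[(A4)] \textit{Coupling.} There is $\beta_0>0$ such that $P_R^\eta$ and $P_R^{\eta'}$ can be coupled with
$$
\mathrm{osc}_{\Lambda_r}(\phi-\phi')\leq C(r/R)^{\beta_0}\|\eta-\eta'\|_\infty\qquad(1\leq r\leq R).
$$
To see this, run the two Langevin dynamics in a stationary coupling with the same noise~\cite{FS}. The difference solves $\partial_tu_i=\sum_{j\sim i}a_{ij}(t)(u_j-u_i)$, with symmetric $a_{ij}(t)\in[c_-,c_+]$. It is bounded by $\|\eta-\eta'\|_\infty$, by the maximum principle. The stated bound is the De Giorgi--Nash H\"older estimate for this equation~\cite{DD}. This use of the estimate is due to Miller~\cite{Mi}.

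\item[(A5)] \textit{Gaussian domination}~\cite{FSS}. Let $\U(x)=x^2/2$. On a torus of even side, for any single-site measure, and whenever $\sum_iu_i=0$,
$$
\mu\bigl(e^{\langle u,X\rangle}\bigr)\leq\exp\{\tfrac12\langle u,(-\Delta)^{-1}u\rangle\}.
$$
For $d=2$, as $N\to\infty$, the quadratic form tends to $-\sum u_ju_k\,\mathfrak a(j-k)$, which is the variance of $\langle u,X\rangle$ for the Gaussian free field on $\mathbb Z^2$. Here $\mathfrak a(k)=g\log(1+|k|)+O(1)$ is the potential kernel. For $k\in\Lambda_R$, the variance of $X_k$ minus its average over $\Lambda_R$ is therefore at most $g\log R+C$. The same holds for the average against the harmonic measure of $\partial\Lambda_R$ seen from $0$. Finally, the Green function of $\Lambda_R$ is at most $g\log(R/(1+|j-k|))+C$, and it equals $g\log(R/(1+|j-k|))+O(1)$ on $\Lambda_{R/2}$. See~\cite{LL} for these potential-theoretic estimates.
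\end{itemize}

\end{document}
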